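\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\ug}{\underline g}
\newcommand{\vol}[1]{\langle #1\rangle}

\begin{document}

\title{Confidence intervals in monotone and convex regression\\ with several covariates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study confidence intervals for the value of a regression function of $d$ variables whose coverage is guaranteed for every sample size and every function of a given shape. For $d=1$, Cai, Low and Xia showed that a single such interval can be, at each monotone or convex function, within a constant factor of the shortest interval designed for that function. We determine what happens in higher dimensions.

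For monotone functions this property fails for every $d\ge2$. The unavoidable loss is a factor $(\log n)^{(d-1)/2+o(1)}$, it occurs even at smooth functions, and an explicit interval loses no more. The loss is specific to confidence statements: we construct a point estimator that has the locally optimal accuracy, up to a constant, at every monotone function. For convex functions, and for monotone convex functions, we construct an interval that is optimal up to a constant at every function, in every dimension.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Suppose that the pairs $(X_i,Y_i)$ follow the regression model
\begin{align}
\label{model}
Y_i=f(X_i)+\e_i,\qquad 1\le i\le n,
\end{align}
where $n\ge3$ and the $X_i$ are i.i.d.\ with a density $g$ on $[0,1]^d$ satisfying $0<\ug\le g\le\bar g<\infty$. Given the design, the errors are independent and sub-Gaussian with a known parameter $\sigma$, that is, $\E^X e^{u\e_i}\le e^{u^2\sigma^2/2}$ for all $u\in\R$. Here $\E^X$ is expectation given $X_1,\dots,X_n$. We speak of the \emph{normal model} if the errors are $N(0,\sigma^2)$. All that is known about $f$ is its shape. It belongs to the class $\M$ of functions that are nondecreasing in each coordinate, to the class $\CC$ of convex functions, or to both. We want a confidence interval for $f(x_0)$ at a given point $x_0\in(0,1)^d$, at a level $1-\alpha$ with $0<\alpha<1/2$.

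For monotone $f$ and $d=1$ there are many proposals. Groeneboom and Jongbloed \cite{GJ} smooth the isotonic least squares estimator and resample residuals. This gives intervals of length $n^{-2/5}$ if $f$ has a positive first and a continuous second derivative. Intervals based on the unsmoothed estimator come from the likelihood ratio \cite{BW}, a modified bootstrap \cite{CJN} or sample splitting \cite{MSK}. For $d\ge2$ there are pivotal intervals \cite{DHZ} and credible intervals \cite{WG}. All these methods rest on limit distributions, and their coverage is proved under assumptions on the behavior of $f$ near $x_0$.

We ask how short an interval can be if nothing but the shape is trusted. Call an interval $I$, computed from the data, \emph{honest} for a class $\F$ if $\PP_f\{f(x_0)\in I\}\ge1-\alpha$ for all $f\in\F$. We measure its length by
\begin{align*}
\ell_f(I)=\E_f\min(|I|,\sigma).
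\end{align*}
The truncation at $\sigma$, the accuracy of one observation at $x_0$, lets us include unbounded classes and the rare designs without points near $x_0$. Following Cai, Low and Xia \cite{CLX}, we compare $I$ with the best that can be done at each individual function. In the normal model, let
\begin{align}
\label{benchmark}
L_n(f;\F)=\inf_{I}\ell_f(I),\qquad \rho_n(\F)=\inf_{I}\,\sup_{f\in\F}\frac{\ell_f(I)}{L_n(f;\F)},
\end{align}
where both infima are over the intervals that are honest for $\F$. In $L_n(f;\F)$ the interval may be tailored to $f$. In $\rho_n(\F)$ one interval has to serve for all $f$, so $\rho_n(\F)$ is the price of not knowing $f$.

Over smoothness classes this price is a power of $n$, see \cite{Low} and \cite{CL04}. That shape constraints change the picture was shown for confidence bands in \cite{HS} and \cite{Duembgen}; a recent development is \cite{DV}. The main result of \cite{CLX}, proved for white noise and for equally spaced designs, is that for $d=1$ the price is bounded, both for monotone and for convex functions. For $d\ge2$, the intervals of \cite{KK} adapt between H\"older classes of monotone functions. The bands of \cite{DMS} adapt to H\"older smoothness for both shapes, with the logarithmic factor that simultaneous coverage requires. To our knowledge it was not known, for either shape, whether the theorem of \cite{CLX} holds when $d\ge2$.

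The answer is different for the two shapes. We prove that, for every $d$,
\begin{align}
\label{summary}
\rho_n(\M)=(\log n)^{(d-1)/2+o(1)},\qquad \rho_n(\CC)\le C,\qquad \rho_n(\M\cap\CC)\le C.
\end{align}
Thus with two or more covariates no honest interval for a monotone function is locally adaptive, whatever method produces it. We also prove that point estimation of a monotone function carries no such price. So the value $f(x_0)$ can be estimated with an accuracy that cannot be certified.

In Section \ref{sec:benchmark} we express $L_n(f;\F)$ in terms of volumes of level sets. Section \ref{sec:monotone} contains the interval for monotone functions and the lower bound. The point estimator is given in Section \ref{sec:estimation}, and the interval for convex functions in Section \ref{sec:convex}. The proofs are in Section \ref{sec:appendix}.

Throughout, $c$ and $C$ are positive constants that depend only on $d,\alpha,x_0,\ug$ and $\bar g$, unless stated otherwise. They never depend on $n$, $\sigma$ or $f$. Inequalities between vectors hold coordinatewise, $|\cdot|$ is Lebesgue measure, $\vol y=y_1\cdots y_d$, and $\delta=\min_j\min(x_{0j},1-x_{0j})$.

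\section{The shortest honest interval at a given function}
\label{sec:benchmark}

For a monotone function, an upper limit for $f(x_0)$ has to come from observations above $x_0$, and a lower limit from observations below it. The useful ones lie in the sets $x_0+D_t^+$ and $x_0-D_t^-$, where
\begin{align*}
D_t^\pm=\left\{y\ge0:\ x_0\pm y\in[0,1]^d,\ |f(x_0\pm y)-f(x_0)|\le t\right\}.
\end{align*}
If $y\in D_t^\pm$, then the whole box $[0,y]$ lies in $D_t^\pm$. For a convex function the corresponding set is the symmetric convex set
\begin{align*}
S_t=\left\{y:\ x_0+y,\ x_0-y\in[0,1]^d,\ f(x_0+y)+f(x_0-y)-2f(x_0)\le t\right\},
\end{align*}
a version of the regions of Macbeath \cite{Macbeath}. Convexity gives
\begin{align}
\label{dilation}
S_{ut}\subset uS_t,\qquad u\ge1.
\end{align}
We put $v(t)=\min(|D_t^+|,|D_t^-|)$ if $\F=\M$, and $v(t)=|S_t|$ if $\F=\CC$ or $\F=\M\cap\CC$. The level at which bias and standard deviation balance is
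\begin{align}
\label{omega}
\omega_n(f;\F)=\sup\left\{t\in(0,\sigma]:\ nt^2v(t)\le\sigma^2\right\}.
\end{align}

\begin{lemma}
\label{lem:benchmark}
Let $\F$ be one of the classes $\M$, $\CC$ and $\M\cap\CC$. Then, for all $f\in\F$,
\begin{align*}
c\,\omega_n(f;\F)\le L_n(f;\F)\le C\,\omega_n(f;\F).
\end{align*}
\end{lemma}

The lower bound comes from a single alternative function, as in \cite{CL04} and \cite{CLX}. The same alternative shows that no point estimator can have an error of smaller order than $\omega_n(f;\F)$ both at $f$ and at the alternative. So $\omega_n(f;\F)$ is also the local benchmark for estimation, in the sense of \cite{CL15}.

\begin{example}
\label{ex:one}
The function $f(x)=x^2+x/5$ on $[0,1]$, used in \cite{GJ}, has $\omega_n(f;\M)\asymp n^{-1/3}$ and $\omega_n(f;\M\cap\CC)\asymp n^{-2/5}$. Intervals of length $n^{-2/5}$ at this function therefore cannot be honest for $\M$, but they can be honest if convexity is assumed as well.
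\end{example}

\begin{example}
\label{ex:product}
For $f(x)=\prod_j(x_j-x_{0j})_+$ we have $|D_t^+|\asymp t\log^{d-1}(1/t)$, so that $\omega_n(f;\M)\asymp(n\log^{d-1}n)^{-1/3}$. The largest box in $D_t^+$ has volume $t$. An interval tailored to $f$ gains by pooling about $\log^{d-1}n$ boxes of different shapes.
\end{example}

\section{Confidence intervals for a monotone function}
\label{sec:monotone}

We describe the interval in a form that also serves for convex functions. A vector is \emph{dyadic} if its coordinates are integer powers of $2$. A \emph{frame} is a pair $A=(y,y')$ of dyadic vectors such that $x_0+y$ and $x_0-y'$ lie in $[0,1]^d$ and $\vol y=\vol{y'}$. This common product is the \emph{size} $w(A)$ of the frame. The frame has two \emph{cells},
\begin{align*}
x_0+\prod_j\left(y_j/2,\,y_j\right]\qquad\text{and}\qquad x_0-\prod_j\left(y'_j/2,\,y'_j\right],
\end{align*}
each of volume $\gamma w(A)$, where $\gamma=2^{-d}$. Let $\hat U_A$ and $\hat L_A$ be the means of the responses in the first and the second cell, and define
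\begin{align*}
\Delta_A=\E^X\bigl(\hat U_A-\hat L_A\bigr),\qquad \tau(A)=f(x_0+y)-f(x_0-y').
\end{align*}
With $q=2$, let $A/q=(y/q,y'/q)$. This is a frame of size $q^{-d}w(A)$. Put $K=4d+4$, a value that is needed only in Section \ref{sec:convex}. If all cells contain observations, the following properties are immediate from the monotonicity of $f$.
\begin{enumerate}
\item[(P1)] $\E^X\hat L_A\le f(x_0)\le\E^X\hat U_A$.
\item[(P2)] $\Delta_A\le K\tau(A)$, $\ \tau(A/q)\le K\Delta_A$ and $\tau(A/q)\le\tau(A)$.
\item[(P3)] $\hat U_A$ and $\hat L_A$ are linear combinations of cell means. The coefficients depend only on the design, and their absolute values add up to at most $K+1$.
\item[(P4)] The cells of $A,A/q,A/q^2,\dots$ are pairwise disjoint.
\end{enumerate}

Split the sample into the first $\lfloor n/2\rfloor$ observations and the rest. We say that a half \emph{fills} $A$ if it has at least $\gamma\ug\,nw(A)/6$ points in each cell of $A$. In that case, by (P3), the statistics $\hat L_A$, $\hat U_A$ and $\hat U_A-\hat L_A$ computed from that half are, given the design, sub-Gaussian around their means with parameter
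\begin{align*}
s(A)=\frac{\kappa\sigma}{\sqrt{nw(A)}},\qquad\text{where }\kappa=(K+1)\sqrt{6/(\gamma\ug)}\ge1.
\end{align*}
A frame $A$ is \emph{available} if $w(A)\ge1/n$, the first half fills $A$ and the second half fills $A/q$. It is \emph{accepted} if it is available and, in the first half,
\begin{align}
\label{accept}
\hat U_A-\hat L_A\le\lambda s(A),\qquad\text{where }\lambda=K+\sqrt{8d\log q}.
\end{align}
Let $\hat A$ be an accepted frame of maximal size, with ties broken by a fixed rule, and let $\hat B=\hat A/q$. The confidence interval is computed from the second half:
\begin{align}
\label{interval}
I_n=\left[\hat L_{\hat B}-z_\alpha s(\hat B),\ \hat U_{\hat B}+z_\alpha s(\hat B)\right],\qquad z_\alpha=\sqrt{2\log(2/\alpha)}.
\end{align}
If no frame is accepted, then $I_n=\R$.

The idea of taking the largest neighborhood that passes a test, and then using independent data, goes back to \cite{Lepski} and \cite{CLX}. What is new for $d\ge2$ is that many frames have the same size, and some of them will pass (\ref{accept}) by chance. The next lemma shows that only frames with a moderate bias contribute to this multiplicity.

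\begin{lemma}
\label{lem:selection}
Suppose that (P1)--(P4) hold. Then $I_n$ covers $f(x_0)$ with probability at least $1-\alpha$, given the design. Suppose further that, for some $t>0$, $M\ge1$ and $a\ge0$:
\begin{enumerate}
\item[(a)] there is a frame $A$ with $\tau(A)\le t$ and $s(A)\le t$;
\item[(b)] for each $w\ge1/n$ and $r\ge t$, at most $M(r/t)^a$ frames $A$ of size $w$ satisfy $s(A)\le r$ and $\tau(A/q)\le r$.
\end{enumerate}
Then $\ell_f(I_n)\le C_a\,t\sqrt{1+\log M}$, where $C_a$ also depends on $a$.
\end{lemma}

For $b\ge1$, we call $f\in\M$ \emph{$b$-regular} if for each $t>0$ there is a vector $y(t)$ with
\begin{align}
\label{regular}
y(t)\in D_t^+\cap D_t^-,\qquad D_{2t}^+\cup D_{2t}^-\subset[0,b\,y(t)].
\end{align}

\begin{theorem}
\label{th:upper}
The interval (\ref{interval}) is honest for $\M$. For all $f\in\M$,
\begin{align*}
\ell_f(I_n)\le C(\log n)^{(d-1)/2}\bigl\{1+(d-1)\log\log n\bigr\}^{1/2}L_n(f;\M).
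\end{align*}
If $f$ is $b$-regular, then $\ell_f(I_n)\le C_b\,L_n(f;\M)$, where $C_b$ also depends on $b$.
\end{theorem}

\begin{remark}
For $d=1$ this is the result of \cite{CLX}, here for a random design. For general $d$, suppose that $|f(x_0\pm y)-f(x_0)|$ lies between $c_1P(y)$ and $c_2P(y)$ for $y\ge0$, where $P(y)=\sum_j\beta_jy_j^{\gamma_j}$, $\beta_j\ge0$ and $\gamma_j>0$. Then (\ref{regular}) holds with $y_j(t)=\min\{\delta,(t/(dc_2\beta_j))^{1/\gamma_j}\}$ and $b=\max\{1/\delta,\max_j(2dc_2/c_1)^{1/\gamma_j}\}$. In particular, a monotone function that is differentiable at $x_0$ with positive partial derivatives is regular. There $I_n$ has length of order $n^{-1/(d+2)}$, without a logarithm.
\end{remark}

The first bound of Theorem \ref{th:upper} reflects that $I_n$ uses one box on each side, whereas a tailored interval pools many, as in Example \ref{ex:product}. One may hope to learn from the data which boxes to pool. Our second theorem shows that this is impossible. Let
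\begin{align*}
\psi_n=\frac{(\log n)^{(d-1)/2}}{(\log\log n)^{(d+2)/2}}\,.
\end{align*}

\begin{theorem}
\label{th:lower}
Consider the normal model with $d\ge2$, and let $r\ge0$ be an integer. There is a $c>0$, which also depends on $r$, with the following property. For every sequence of intervals $J_n$ that are honest for $\M$, there are $r$ times continuously differentiable functions $f_n\in\M$ such that
\begin{align}
\label{lower}
\liminf_{n\to\infty}\PP_{f_n}\bigl\{\min(|J_n|,\sigma)\ge c\,\psi_nL_n(f_n;\M)\bigr\}\ge1-2\alpha.
\end{align}
There is also a single $r$ times continuously differentiable $f\in\M$ for which (\ref{lower}) holds along a subsequence with $f_n=f$.
\end{theorem}

Theorems \ref{th:upper} and \ref{th:lower} give, for $d\ge2$ and large $n$,
\begin{align}
\label{sandwich}
c\,\frac{(\log n)^{(d-1)/2}}{(\log\log n)^{(d+2)/2}}\le\rho_n(\M)\le C(\log n)^{(d-1)/2}(\log\log n)^{1/2},
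\end{align}
and hence the first statement in (\ref{summary}).

Here is the plan of the proof of Theorem \ref{th:lower}. We anchor $m\asymp(\log n/\log\log n)^{d-1}$ boxes of equal volume at $x_0$, with shapes so different that their overlap is statistically invisible. Monotonicity then places no restriction on the $m$ values of $f$ in these boxes, except that they are at least $f(x_0)$. Each value is observed with a standard error of order $s$, say. If a fixed fraction of the values equals $f(x_0)$, a tailored interval has length $s/\sqrt m$. An honest interval that does not know where these values are must bound the minimum of $m$ normal means from above, and it cannot do so with an accuracy better than $s/(\log m)^{3/2}$. This last rate was found for the minimum of normal means in \cite{CDRV}. We derive it by matching moments, a technique from \cite{LNS} and \cite{CL11}.

\section{Point estimation of a monotone function}
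\label{sec:estimation}

An estimator, unlike an interval, may exploit the observations that are neither above nor below $x_0$. If $y\in D_t^+$ and $y'\in D_t^-$, then $f$ is within $t$ of $f(x_0)$ on the whole box $[x_0-y',x_0+y]$. When $y$ and $y'$ have different shapes, this box is much larger than $[0,y]$ and $[0,y']$. The following lemma shows that this gain makes up for the inability to pool. We write $y\vee y'$ for the coordinatewise maximum.

\begin{lemma}
\label{lem:join}
Let $E$ and $E'$ be finite sets of dyadic vectors with $\sum_{y\in E}\vol y\ge V$ and $\sum_{y'\in E'}\vol{y'}\ge V$, where $V>0$. Then there are $y\in E$ and $y'\in E'$ such that
\begin{align*}
\vol{y\vee y'}\,\min\bigl(\vol y,\vol{y'}\bigr)\ge c_0V^2,
\end{align*}
where $c_0>0$ depends only on $d$.
\end{lemma}

Let $\mathcal Y^\pm$ be the set of dyadic vectors $y$ with all $y_j\ge n^{-2}$ and $x_0\pm y\in[0,1]^d$. For $y\in\mathcal Y^+$ and $y'\in\mathcal Y^-$, define the box
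\begin{align*}
B=B(y,y')=x_0+\prod_jT_j,\qquad T_j=\begin{cases}[0,y_j]&\text{if }y_j\ge y'_j,\\ [-y'_j,0]&\text{otherwise.}\end{cases}
\end{align*}
It lies in $[x_0-y',x_0+y]$ and has volume $\vol{y\vee y'}$. Using the full sample, let $N_B$ be the number of design points in $B$ and $\bar Y_B$ the mean of their responses. For a constant $\lambda_0$, and ignoring boxes with $N_B=0$, put
\begin{align*}
a^+(y)&=\max_{y'\in\mathcal Y^-}\left\{\bar Y_B-\frac{\lambda_0\sigma}{\sqrt{N_B}}\left(\frac{|B|}{\vol y}\right)^{1/4}\right\},&
a^-(y')&=\min_{y\in\mathcal Y^+}\left\{\bar Y_B+\frac{\lambda_0\sigma}{\sqrt{N_B}}\left(\frac{|B|}{\vol{y'}}\right)^{1/4}\right\},
\end{align*}
with $\max\emptyset=-\infty$ and $\min\emptyset=\infty$. These are penalized versions of the inner maximum and minimum in the block estimators of \cite{FLN}, \cite{DZ} and \cite{HZ}. We replace the outer minimum and maximum of those estimators by a comparison of volumes:
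\begin{align}
\label{estimator}
\hat\theta_n=\inf\bigl\{\theta:\Sigma^+(\theta)\ge\Sigma^-(\theta)\bigr\},\qquad
\Sigma^+(\theta)=\sum_{y:\,a^+(y)\le\theta}\vol y,\quad\Sigma^-(\theta)=\sum_{y':\,a^-(y')\ge\theta}\vol{y'}.
\end{align}

\begin{theorem}
\label{th:estimator}
There are constants $\lambda_0$ and $C$ such that, for all $f\in\M$ and all $n$,
\begin{align*}
\PP_f\left\{\min\bigl(|\hat\theta_n-f(x_0)|,\sigma\bigr)\le C\,L_n(f;\M)\right\}\ge1-\alpha.
\end{align*}
\end{theorem}

\begin{remark}
Let $d\ge2$ and $\alpha<1/3$. At the functions of Theorem \ref{th:lower}, with probability at least $1-3\alpha-o(1)$, the honest interval is longer than the error of $\hat\theta_n$ by a factor of at least $c\psi_n$. Hence no resampling scheme, and no other method, gives honest intervals whose length has the order of the estimation error.
\end{remark}

\section{Confidence intervals for a convex function}
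\label{sec:convex}

For convex functions the set $S_t$ can have any orientation, and the number of candidate shapes is a power of $n$. Nevertheless no logarithm is lost. The reason is (\ref{dilation}): a shape that is far from the best one has a large bias, and is therefore easily rejected.

Let $Q=[-1,1]^d$. Fix affinely independent points $b_0,\dots,b_d$ in the interior of $Q$ with sum zero, and let $b_*=(b_1+\dots+b_d)/(d+1)$. For $l\in\{0,\dots,d,*\}$ put $B_l=b_l+Q/q$. Here $q$ is a power of $2$, depending only on $d$, that is so large that the following two conditions hold.
\begin{enumerate}
\item[(i)] The cubes $B_l$ are pairwise disjoint subsets of $Q\setminus(Q/q)$.
\item[(ii)] For any choice of $y_l\in B_l$, each point of $Q/q$ has barycentric coordinates at least $1/(2d+2)$ with respect to $y_0,\dots,y_d$, and so has each point of $B_*$ with respect to $0,y_1,\dots,y_d$.
\end{enumerate}
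Such a $q$ exists, since all these coordinates tend to $1/(d+1)$ as $q\to\infty$.

Let $\mathcal A$ be the set of matrices $A=\Gamma Z$, where $\Gamma$ is diagonal with dyadic diagonal and $Z$ is an upper triangular integer matrix with unit diagonal. A \emph{frame} is now a matrix $A\in\mathcal A$ with $x_0+AQ\subset[0,1]^d$, and its size is $w(A)=\det A$. Its cells are the sets $x_0+AB_l$, which have volume $\gamma w(A)$ with $\gamma=(2/q)^d$. Let $\bar X_l$ and $\bar Y_l$ be the means of the design points and of the responses in cell $l$. Write
\begin{align*}
x_0=\sum_{l=0}^d\mu_l\bar X_l,\qquad \bar X_*=\nu_0x_0+\sum_{l=1}^d\nu_l\bar X_l,
\end{align*}
with $\sum_l\mu_l=\sum_l\nu_l=1$. We obtain an upper limit by interpolation and a lower limit by extrapolation:
\begin{align}
\label{convexUL}
\hat U_A=\sum_{l=0}^d\mu_l\bar Y_l,\qquad \hat L_A=\frac1{\nu_0}\Bigl(\bar Y_*-\sum_{l=1}^d\nu_l\bar Y_l\Bigr).
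\end{align}
Finally, put $\tau(A)=\sup_{y\in AQ}\{f(x_0+y)+f(x_0-y)-2f(x_0)\}$, so that $\tau(A)\le t$ if and only if $AQ\subset S_t$.

\begin{theorem}
\label{th:convex}
Let $I_n$ be defined by (\ref{accept}) and (\ref{interval}), with the frames of this section. Then $I_n$ is honest for $\CC$. If $\F=\CC$ or $\F=\M\cap\CC$, then
\begin{align*}
\ell_f(I_n)\le C\,L_n(f;\F)\qquad\text{for all }f\in\F\text{ and all }n.
\end{align*}
\end{theorem}

\begin{remark}
Suppose that, in some linear coordinates, $f(x_0+y)+f(x_0-y)-2f(x_0)$ is comparable to $y_1^2+\dots+y_k^2$, where $0\le k\le d$. Then $I_n$ has length of order $n^{-2/(k+4)}$, without knowledge of $k$ or of the coordinates. This ranges from $n^{-1/2}$ for affine functions to $n^{-2/(d+4)}$ for functions with a positive definite Hessian. At the vertex of the cone $\|x-x_0\|$ the order is $n^{-1/(d+2)}$.
\end{remark}

The geometric input for Theorem \ref{th:convex} is that $\mathcal A$ approximates every shape, but contains few matrices that approximate a given one.

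\begin{lemma}
\label{lem:net}
Let $S=-S$ be a compact convex subset of $\R^d$ with nonempty interior.
\begin{enumerate}
\item[(i)] There is an $A\in\mathcal A$ with $AQ\subset S$ and $\det A\ge2^{-d(d+2)}|S|$.
\item[(ii)] For each $w>0$, at most $C(|S|/w)^{2d}$ matrices $A\in\mathcal A$ satisfy $\det A=w$ and $AQ\subset S$.
\end{enumerate}
\end{lemma}

In particular there are $O(n^{2d})$ available frames, so for fixed $d$ the interval can be computed in polynomial time.

\section{Conclusion}
\label{sec:conclusion}

With one covariate, monotonicity and convexity both allow honest intervals that are nearly as short as possible at every function. With several covariates only convexity does. For monotone functions the price is $(\log n)^{(d-1)/2+o(1)}$. It is not paid at regular functions, it disappears if the function is also known to be convex or concave, and it does not arise in point estimation.

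Some questions remain. The bounds (\ref{sandwich}) determine the power of $\log n$, but not the power of $\log\log n$. The constants in our upper bounds are large and grow quickly with $d$, and we have not tried to reduce them. Finally, the procedures use the parameter $\sigma$. Any upper bound for it preserves coverage, and overstating $\sigma$ by a factor $u$ increases (\ref{omega}) by a factor of at most $u$. For responses in $[0,1]$ one can always take $\sigma=1/2$.

\section{Appendix}
\label{sec:appendix}

We use two standard inequalities. In the normal model, Pinsker's inequality bounds the total variation distance between the laws of the sample under $f$ and $f_1$:
\begin{align}
\label{pinsker}
d_{TV}(\PP_f,\PP_{f_1})\le\frac{\sqrt{n\bar g}}{2\sigma}\,\|f-f_1\|_2.
\end{align}
For a binomial variable $N$, Chernoff's bounds are
\begin{align}
\label{chernoff}
\PP(N<\mu/2)\le e^{-\mu/8}\ \text{ if }\E N\ge\mu,\qquad \PP(N>2\mu)\le e^{-\mu/3}\ \text{ if }\E N\le\mu.
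\end{align}
We abbreviate $\omega=\omega_n(f;\F)$. Since $v$ is nondecreasing and $v\le1$, we have $\omega\ge\sigma/\sqrt n$ and
\begin{align}
\label{balance}
v(\omega/2)\le\frac{4\sigma^2}{n\omega^2},\qquad v(2\omega)>\frac{\sigma^2}{4n\omega^2}\quad\text{if }\omega\le\sigma/2.
\end{align}
All upper bounds of the form $\ell_f(I)\le C\omega$ are trivial if $\omega>\sigma/2$. In their proofs we therefore assume $\omega\le\sigma/2$.

\begin{proof}[Proof of Lemma \ref{lem:benchmark}]
We first show that for each $t>0$ there is an $f_1\in\F$ with
\begin{align}
\label{alternative}
|f_1(x_0)-f(x_0)|=t,\qquad\|f_1-f\|_2^2\le Ct^2v(t).
\end{align}

Let $\F=\M$, and suppose by symmetry that $v(t)=|D_t^+|$. Put $f_1=\max\{f,f(x_0)+t\}$ on $\{x\ge x_0\}$, and $f_1=f$ elsewhere. Then $f_1\in\M$ and $0\le f_1-f\le t\,1_{x_0+D_t^+}$, which gives (\ref{alternative}).

Let $\F=\CC$. We use centered sections, as in \cite{Caffarelli}; the comparison of their volume with that of Macbeath regions is classical, see \cite{BL}. For $p\in\R^d$, define the concave function
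\begin{align*}
h_p(x)=f(x_0)+t+p^T(x-x_0)-f(x),\qquad x\in[0,1]^d.
\end{align*}
The integral $\int(h_p)_+\,dx$ is convex in $p$, and it tends to infinity with $\|p\|$ because $x_0$ is an interior point. Let $p$ be a minimizer, and let $G=\{x\in(0,1)^d:h_p(x)>0\}$, an open convex set. On each ray from $x_0$ the function $h_p$ has at most one zero, so $\{h_p=0\}$ is a null set. Differentiation in $p$ therefore gives $\int_G(x-x_0)\,dx=0$. By Minkowski's inequality for the centroid of a convex body \cite{BF},
\begin{align*}
-(G-x_0)/d\subset G-x_0.
\end{align*}
So if $y\in G-x_0$, then $h_p$ is positive at $x_0+y/d$ and at $x_0-y/d$. Adding the two values shows that $y/d\in S_{2t}\subset2S_t$. Hence $|G|\le(2d)^d|S_t|$. Moreover, $x_0$ is a convex combination of $x_0+y$ and $x_0-y/d$, with weight $1/(d+1)$ on the first point. By concavity, $h_p\le(d+1)t$ on $G$. The function $f_1=f+(h_p)_+$ is the maximum of $f$ and an affine function, so it is convex, and it satisfies (\ref{alternative}).

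Let $\F=\M\cap\CC$, and take the same $p$. If $p_j<0$, then $h_p(x_0-ue_j)\ge t+u|p_j|$ for $0<u<\delta$, so that $|p_j|\le dt/\delta$. Let $p^+$ be the coordinatewise positive part of $p$. Then $|h_{p^+}-h_p|\le C_1t$, with $C_1=d^2/\delta$. By concavity,
\begin{align*}
\{h_{p^+}>0\}\subset\{h_p>-C_1t\}\subset x_0+(1+C_1)(G-x_0).
\end{align*}
So $f_1=f+(h_{p^+})_+$ satisfies (\ref{alternative}). It is the maximum of $f$ and a nondecreasing affine function, and hence belongs to $\M\cap\CC$.

Now take $t=c\omega$ with $c\le1/2$. By (\ref{pinsker}), (\ref{balance}) and (\ref{alternative}), we have $d_{TV}(\PP_f,\PP_{f_1})\le(1-2\alpha)/2$ if $c$ is small enough. Under $\PP_f$, an honest interval then contains both $f(x_0)$ and $f_1(x_0)$ with probability at least $(1-2\alpha)/2$. This proves the lower bound.

For the upper bound with $\F=\M$, let $t=2\omega$. Let $N^\pm$ be the number of design points in $x_0\pm D_t^\pm$, and $\bar Y^\pm$ the mean of their responses. The interval
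\begin{align*}
\left[\bar Y^--z_\alpha\sigma/\sqrt{N^-},\ \bar Y^++z_\alpha\sigma/\sqrt{N^+}\right],
\end{align*}
taken to be $\R$ if $N^+N^-=0$, is honest for $\M$. Its truncated expected length at $f$ is at most $2t+C\sigma\sum_\pm\E(N^\pm+1)^{-1/2}$. Since $\E(N+1)^{-1}\le1/\E N$ for binomial $N$, this is at most $C\omega$ by (\ref{balance}). For the other two classes, the upper bound is (\ref{convexfinal}) below, whose proof does not use the present lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:selection}]
Condition on the design and on the responses of the first half. Then $\hat B$ is fixed, and it is filled by the second half. By (P1), each endpoint of $I_n$ fails with probability at most $\exp(-z_\alpha^2/2)=\alpha/2$. This proves the coverage. Put $\beta=q^{d/2}$, so that $s(A/q)=\beta s(A)$. By (P2), the conditional expectation of $|I_n|$ is at most
\begin{align}
\label{condlength}
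K\tau(\hat A/q)+(2z_\alpha+1)\beta s(\hat A).
\end{align}

By dividing the frame in (a) by a power of $q$, we get a frame $A_0$ with $\tau(A_0)\le t\le s(A_0)\le\beta t$. Let $A_k=A_0/q^k$ and $t_k=s(A_k)=\beta^kt_0$. If $t_0>\kappa\sigma$, the length bound is trivial. Otherwise, let $k^*$ be the largest $k$ with $t_k\le\kappa\sigma$, which is the same as $w(A_k)\ge1/n$. Let $E_k$ be the event that no frame with $s(A)\le t_k$ is accepted, and let $E_{-1}$ be the sure event.

We first bound $\PP(E_k)$ for $0\le k\le k^*$. For $i\le k/2$ we have $nw(A_i)=\kappa^2\sigma^2/t_i^2\ge\beta^{k}$. By (\ref{chernoff}), the frame $A_i$ is unavailable with probability at most $C\exp(-c\beta^k)$. Condition on a design for which all these frames are available. By (P4) their tests (\ref{accept}) are independent. By (P2) we have $\Delta_{A_i}\le Ks(A_i)$, so each frame fails its test with probability at most $\exp\{-(\lambda-K)^2/2\}=\beta^{-8}$. Hence
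\begin{align}
\label{Ek}
\PP(E_k)\le\beta^{-8(\lfloor k/2\rfloor+1)}+C(k+1)\exp(-c\beta^k)\le C\beta^{-4k}.
\end{align}

Next, let $\xi_k$ be the largest value of $\tau(A/q)$ among the accepted frames with $s(A)\le t_k$, and $\xi_k=0$ if there are none. Since sizes are powers of $2$, such a frame has $s(A)^2=2^{-l}t_k^2$ for an integer $l\ge0$. Let $x\ge2K\lambda$ and $i\ge0$, and consider the frames with a given $l$ and with
\begin{align*}
2^ixt_k<\tau(A/q)\le2^{i+1}xt_k.
\end{align*}
By (b), at most $M(2^{i+1}x\beta^{k+1})^a$ of them have size at least $1/n$. If one of them is available, then $\Delta_A\ge2^ixt_k/K\ge2\lambda s(A)$ by (P2). It is therefore accepted with probability at most
\begin{align*}
\exp\left\{-\frac{(2^ixt_k/K)^2}{8s(A)^2}\right\}=\exp\left\{-\frac{4^i2^lx^2}{8K^2}\right\}.
\end{align*}
Summation over $i$ and $l$ gives $\PP(\xi_k>xt_k)\le C_aM\beta^{ak}\exp\{-x^2/(16K^2)\}$. It follows that
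\begin{align}
\label{xi}
\E\,\xi_k^2\le C_at_k^2\,(1+\log M+k).
\end{align}

If $E_{k^*}$ does not occur, let $k$ be the first index for which $E_k$ does not occur. Then $E_{k-1}$ occurs, $s(\hat A)\le t_k$ and $\tau(\hat A/q)\le\xi_k$. By (\ref{condlength}),
\begin{align*}
\ell_f(I_n)\le\sigma\,\PP(E_{k^*})+C\sum_{k=0}^{k^*}\E\bigl\{(\xi_k+t_k)1_{E_{k-1}}\bigr\}.
\end{align*}
We have $\sigma\le\beta^{k^*+1}t_0$. Hence (\ref{Ek}), (\ref{xi}) and the Cauchy--Schwarz inequality give
\begin{align*}
\ell_f(I_n)\le Ct_0+C_at_0\sum_{k\ge0}\beta^{-k}\sqrt{1+\log M+k}\le C_a\,t\sqrt{1+\log M}.
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:upper}]
Honesty follows from Lemma \ref{lem:selection}. Put $V=\sigma^2/(4n\omega^2)$, so that $V\ge1/n$ and $|D_{2\omega}^\pm|>V$ by (\ref{balance}). For $0<w\le1$,
\begin{align*}
\left|\{y\in[0,1]^d:\vol y\le w\}\right|=w\sum_{i=0}^{d-1}\frac{\log^i(1/w)}{i!}\,.
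\end{align*}
For $w=cV/(\log n)^{d-1}$ with $c$ small, this is less than $V$. So each of the sets $D_{2\omega}^\pm$ contains a vector with product larger than $w$. Round the coordinates of these two vectors down to powers of $2$, and then decrease one coordinate to make the products equal. This gives a frame with
\begin{align*}
\tau(A)\le4\omega,\qquad s(A)\le C\omega(\log n)^{(d-1)/2}.
\end{align*}
There are at most $M=(1+\log_2n)^{2(d-1)}$ frames of any given size $w\ge1/n$. Lemma \ref{lem:selection} with $a=0$, together with Lemma \ref{lem:benchmark}, gives the first bound.

Now let $f$ be $b$-regular. Then $\vol{y(2\omega)}\ge b^{-d}V$. Rounding this vector down and using it on both sides gives (a) with $t=C_b\omega$, where we take $C_b\ge1$. To verify (b), put $y_*=y(\omega/2)$. By (\ref{regular}) and (\ref{balance}) we have $\vol{y_*}\le4\sigma^2/(n\omega^2)$. Since $y(2u)\in D_{2u}^+\subset[0,b\,y(u)]$ for all $u>0$, induction gives
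\begin{align*}
D_r^\pm\subset[0,b^ky_*]\qquad\text{for }r\ge\omega,\ \text{ where }k=\lceil\log_2(2r/\omega)\rceil.
\end{align*}
Let $A=(y,y')$ be a frame of size $w$ with $s(A)\le r$ and $\tau(A/2)\le r$. Then $y,y'\le2b^ky_*$ and $w\ge\sigma^2/(nr^2)$. So each coordinate of $y$ and of $y'$ is within a factor
\begin{align*}
W=(2b^k)^d\vol{y_*}/w\le4(2b^k)^d(r/\omega)^2
\end{align*}
of the corresponding coordinate of $2b^ky_*$. The number of such frames is therefore at most $(1+\log_2W)^{2d}\le C_b\,r/\omega$. Thus (b) holds with $a=1$ and with $M$ depending only on $b$ and the fixed constants. The second bound follows from Lemmas \ref{lem:selection} and \ref{lem:benchmark}.
\end{proof}

For Theorem \ref{th:lower} we need two mixing distributions that are hard to tell apart, and of which only the first reaches down to zero.

\begin{lemma}
\label{lem:moments}
Let $k\ge1$ be an integer, $s>0$, $H=s\sqrt k$ and $u=H/(k^2+1)$. There are probability measures $G_0$ on $[0,H]$ and $G_1$ on $[u,H]$, with $G_0(\{0\})\ge2/5$, such that
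\begin{align*}
d_{TV}\bigl(G_0*N(0,s_1^2),\,G_1*N(0,s_1^2)\bigr)\le C(e/4)^{k/2}\qquad\text{for all }s_1\ge s.
\end{align*}
\end{lemma}

\begin{proof}
Let $x_l=u+(H-u)\{1-\cos(l\pi/k)\}/2$ for $0\le l\le k$. By Lagrange interpolation, $p(0)=\sum_lc_lp(x_l)$ for all polynomials $p$ of degree at most $k$. Here $c_l=\prod_{j\ne l}x_j/(x_j-x_l)$ has the sign $(-1)^l$, and $\sum_lc_l=1$. Take $p(x)=T_k\{1-2(x-u)/(H-u)\}$, where $T_k$ is the Chebyshev polynomial. Then $p(x_l)=(-1)^l$, so
\begin{align*}
\sum_l|c_l|=T_k(1+2/k^2)\le T_k\{\cosh(2/k)\}=\cosh2<4.
\end{align*}
Let $G_0$ have weight $1$ at $0$ and weights $|c_l|$ at the $x_l$ with odd $l$. Let $G_1$ have weights $c_l$ at the $x_l$ with even $l$. Both have total weight $(1+\sum_l|c_l|)/2\le5/2$, and we normalize them. The resulting probability measures have the same first $k$ moments, and $G_0(\{0\})\ge2/5$.

After the substitution $\vartheta=(\theta-H/2)/s_1$, the noise is standard normal and $|\vartheta|\le\sqrt k/2$. Let $\mu_{0j}$ and $\mu_{1j}$ be the $j$th moments of $\vartheta$ under $G_0$ and $G_1$. We have $\varphi(x-\vartheta)=\varphi(x)\sum_j\vartheta^j\mathrm{He}_j(x)/j!$, where the Hermite polynomials $\mathrm{He}_j$ are orthogonal in $L_2(\varphi)$ with squared norms $j!$. By the Cauchy--Schwarz inequality, the squared $L_1$ distance between the two mixtures is at most
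\begin{align*}
\sum_{j>k}\frac{(\mu_{0j}-\mu_{1j})^2}{j!}\le4\sum_{j>k}\frac{(k/4)^j}{j!}\le4\sum_{j>k}(e/4)^j,
\end{align*}
where we used $j!\ge(k/e)^j$ for $j>k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
Translate the cube so that $x_0=0$. In this proof $n$ is large, constants may depend on $r$, and $\mathbf 1=(1,\dots,1)$.

\emph{The boxes.} Let
\begin{align*}
\eta=\frac1{8d(3r+1)},\qquad\Lambda=(\log n)^{2d},\qquad J=\left\lfloor\frac{\eta\log n}{\log\Lambda}\right\rfloor,\qquad m=J^{d-1}.
\end{align*}
For $i\in\{1,\dots,J\}^{d-1}$, define
\begin{align*}
R_i=\prod_{l<d}\left[0,n^{-\eta}\Lambda^{-i_l}\right]\times\left[0,n^{-\eta}\Lambda^{i_1+\dots+i_{d-1}-(d-1)J}\right].
\end{align*}
All sides of these $m$ boxes have lengths in $[n^{-d\eta},n^{-\eta}]$, and all boxes have the same volume $V\ge n^{-2d\eta}$. Two different boxes intersect in a volume of at most $V/\Lambda$. Let $O$ be the set of points that lie in at least two boxes. Then
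\begin{align}
\label{overlap}
[0,n^{-d\eta}]^d\subset O,\qquad|O|\le m^2V/\Lambda\le V/(\log n)^2.
\end{align}

\emph{The functions.} Take $H$, $u$, $G_0$ and $G_1$ from Lemma \ref{lem:moments}, with $s=\sigma/\sqrt{2\bar gnV}$ and $k=\lceil8\log m\rceil$. For $j\in\{0,1\}$ and $\theta\in[ju,H]^m$, define on $\R^d$
\begin{align*}
F_{j,\theta}(x)=\begin{cases}
0&\text{if }x\notin[0,\infty)^d,\\
ju&\text{if }x\in O,\\
\theta_i&\text{if }x\in R_i\setminus O,\\
H&\text{otherwise.}
\end{cases}
\end{align*}
This function is nondecreasing. Indeed, if $0\le x\le x'$, then $x'\in O$ implies $x\in O$, and $x'\in R_i$ implies $x\in R_i$.

Let $\phi$ be a $C^\infty$ probability density supported in $[0,1]^d$, and put
\begin{align*}
\tilde F_{j,\theta}(x)=\int F_{j,\theta}(x+\epsilon z)\phi(z)\,dz,\qquad\epsilon=n^{-3d\eta}.
\end{align*}
This function is smooth and nondecreasing. By (\ref{overlap}), $\tilde F_{j,\theta}(0)=ju$, and $\tilde F_{0,\theta}$ vanishes on $\{x\le\frac12n^{-d\eta}\mathbf 1\}$. Its derivatives of orders $0,\dots,r$ are bounded by
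\begin{align}
\label{smoothnorm}
CH\epsilon^{-r}\le C\sigma\sqrt k\,n^{-3/8}\le\sigma n^{-1/4}.
\end{align}
The discontinuities of $F_{j,\theta}$ lie on at most $d(m+1)$ hyperplanes orthogonal to the axes. So, within the cube, $\tilde F_{j,\theta}=F_{j,\theta}$ outside a set of volume $d(m+1)\epsilon$, and
\begin{align}
\label{smoothing}
n\|\tilde F_{j,\theta}-F_{j,\theta}\|_2^2/\sigma^2\le Ckm\epsilon/V\le Ckm\,n^{-d\eta}\to0.
\end{align}

\emph{The mixtures.} Let $f_0$ be any nondecreasing function on the cube that vanishes on $\{x\le n^{-\eta}\mathbf 1\}$. Let $\PP_j$ be the law of the sample if the regression function is $f_0+\tilde F_{j,\theta}$ and the $\theta_i$ are drawn independently from $G_j$. We claim that $d_{TV}(\PP_0,\PP_1)\to0$, uniformly in $f_0$.

By (\ref{pinsker}) and (\ref{smoothing}), we may replace $\tilde F_{j,\theta}$ by $F_{j,\theta}$. By (\ref{pinsker}) and (\ref{overlap}), we may then replace the value $u$ on $O$ by $0$, at a cost of at most $1/\log n$, since $u\le s$. After these changes the two mixtures differ only on the sets $R_i\setminus O$. By (\ref{chernoff}), with probability tending to one each of these sets contains at most $2\bar gnV$ design points. Given such a design, the responses in different sets are independent. In each set the mean response is sufficient for $\theta_i$, and its standard error is at least $s$. By Lemma \ref{lem:moments}, the conditional total variation distance is at most $Cm(e/4)^{k/2}\le Cm^{-1/2}$. This proves the claim.

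\emph{Proof of (\ref{lower}).} Honesty gives $\PP_0(0\in J_n)\ge1-\alpha$ and $\PP_1(u\in J_n)\ge1-\alpha$. Hence $\PP_0(|J_n|\ge u)\ge1-2\alpha-o(1)$. Under $G_0$, at least $m/5$ of the $\theta_i$ are zero with probability tending to one. So there is a $\theta$ with at least $m/5$ zero coordinates such that the function $f_n=f_0+\tilde F_{0,\theta}$ satisfies
\begin{align}
\label{long}
\PP_{f_n}(|J_n|\ge u)\ge1-2\alpha-o(1).
\end{align}
This function vanishes on $\{x\le0\}$. It also vanishes on a subset of $\{x\ge0\}$ of volume at least
\begin{align*}
\frac m5(V-|O|)-d(m+1)\epsilon\ge\frac{mV}{10}.
\end{align*}
Therefore $v(t)\ge mV/10$ for all $t>0$, and
\begin{align}
\label{short}
\omega_n(f_n;\M)\le\sigma\sqrt{10/(nmV)}\le Cs/\sqrt m.
\end{align}
We have $sk^{-3/2}/2\le u\le\sigma$, $\ m\asymp(\log n/\log\log n)^{d-1}$ and $k\asymp\log\log n$. So Lemma \ref{lem:benchmark} gives
\begin{align*}
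u/L_n(f_n;\M)\ge c\sqrt m\,k^{-3/2}\ge c\,\psi_n.
\end{align*}
With $f_0=0$, this and (\ref{long}) prove (\ref{lower}).

\emph{A single function.} Choose large sample sizes $n_1<n_2<\dots$ with $n_{l+1}\ge n_l^8$ and $n_{l+1}^{-\eta}\le\frac12n_l^{-d\eta}$. Let $\tilde F_l$ be the function $\tilde F_{0,\theta}$ constructed above for $n=n_l$ and $f_0=\tilde F_1+\dots+\tilde F_{l-1}$. This $f_0$ vanishes on $\{x\le n_l^{-\eta}\mathbf 1\}$, as required. By (\ref{smoothnorm}), the sum $f=\sum_l\tilde F_l$ is $r$ times continuously differentiable. It belongs to $\M$, it has $f(0)=0$, and it differs from $f_{n_l}=\tilde F_1+\dots+\tilde F_l$ by at most $2\sigma n_l^{-2}$.

By (\ref{pinsker}), inequality (\ref{long}) remains true for $f$ at $n=n_l$. Moreover, $f$ satisfies $v(t)\ge mV/10$ for $t\ge2\sigma n_l^{-2}$, so (\ref{short}) remains true as well. This proves the last statement.
\end{proof}

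\begin{proof}[Proof of Lemma \ref{lem:join}]
By symmetry we may assume that the largest product in $E\cup E'$ is attained at some $y'\in E'$. For $y\in E$, write $y_j=2^{k_j}y'_j$ and put $h=\sum_j\max(-k_j,0)$. Then $\vol{y\vee y'}=2^h\vol y$. Since $\sum_jk_j\le0$, we also have $\sum_j|k_j|\le2h$. Hence
\begin{align*}
\vol y=2^{-h/2}\bigl(\vol{y\vee y'}\vol y\bigr)^{1/2}\le2^{-\sum_j|k_j|/4}\bigl(\vol{y\vee y'}\vol y\bigr)^{1/2}.
\end{align*}
Summation over $y\in E$ gives
\begin{align*}
V\le\Bigl(\sum_{k\in\mathbb Z}2^{-|k|/4}\Bigr)^d\max_{y\in E}\bigl(\vol{y\vee y'}\vol y\bigr)^{1/2}.
\end{align*}
Since $\vol y\le\vol{y'}$ for all $y\in E$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:estimator}]
By Lemma \ref{lem:benchmark} it suffices to prove the statement with $\omega$ in place of $L_n(f;\M)$. It is trivial if $\omega$ exceeds a fixed small multiple of $\sigma$. So we put $t=2\omega$ and $V=\sigma^2/(nt^2)$, and we may assume that $nV$ exceeds any given constant. By (\ref{balance}), $|D_t^\pm|>V$.

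Every point of $D_t^+$ with all coordinates at least $2n^{-2}$ lies in a box $\prod_j[y_j,2y_j)$ with $y\in\mathcal Y^+\cap D_t^+$, and this box has volume $\vol y$. Hence
\begin{align*}
\sum_{y\in\mathcal Y^+\cap D_t^+}\vol y\ge V-2dn^{-2}\ge V/2.
\end{align*}
Call $y\in\mathcal Y^+\cap D_t^+$ \emph{good} if it has the following two properties:
\begin{enumerate}
\item[(i)] $a^+(y)\le f(x_0)+t$;
\item[(ii)] $N_B\ge\ug\,n|B|/2$ for all boxes $B=B(y,y')$ with $|B|\vol y\ge c_0V^2/16$.
\end{enumerate}
For fixed $y$, each box $B(y,y')$ has volume $2^k\vol y$ for some integer $k\ge0$, and there are at most $2^d(k+1)^d$ different boxes with a given $k$. On all of them $f\le f(x_0)+t$. So (i) fails with probability at most
\begin{align*}
\sum_{k\ge0}2^d(k+1)^d\exp\bigl(-\lambda_0^2\,2^{k/2}/2\bigr).
\end{align*}
A box in (ii) has $|B|^2\ge2^kc_0V^2/16$. By (\ref{chernoff}), property (ii) fails with probability at most $\sum_{k\ge0}2^d(k+1)^d\exp(-c\,nV2^{k/2})$. If $\lambda_0$ and $nV$ are large enough, each $y$ is therefore good with probability at least $1-\alpha/4$. By Markov's inequality, with probability at least $1-\alpha/2$,
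\begin{align}
\label{goodmass}
\sum_{y\text{ good}}\vol y\ge V/4.
\end{align}

Assume (\ref{goodmass}). Then $\Sigma^+(\theta)\ge V/4$ for all $\theta\ge f(x_0)+t$. Now let $\theta$ be any number with $\Sigma^-(\theta)\ge V/4$. By Lemma \ref{lem:join} there are a good $y$ and a $y'$ with $a^-(y')\ge\theta$ such that $B=B(y,y')$ satisfies $|B|\min(\vol y,\vol{y'})\ge c_0V^2/16$. By (ii), the penalties of this box in $a^+(y)$ and in $a^-(y')$ are both at most
\begin{align*}
\lambda_0\sigma\sqrt{2/(\ug\,n)}\,\bigl(c_0V^2/16\bigr)^{-1/4}=C_2t.
\end{align*}
Consequently
\begin{align*}
\theta\le a^-(y')\le\bar Y_B+C_2t\le a^+(y)+2C_2t\le f(x_0)+(1+2C_2)t.
\end{align*}
So for all $\theta>f(x_0)+(1+2C_2)t$ we have $\Sigma^-(\theta)<V/4\le\Sigma^+(\theta)$. This implies $\hat\theta_n\le f(x_0)+(1+2C_2)t$.

The same argument applies to $\mathcal Y^-\cap D_t^-$, with the same count of boxes for fixed $y'$. It shows that, with probability at least $1-\alpha/2$, we have $\Sigma^+(\theta)<V/4\le\Sigma^-(\theta)$ for all $\theta<f(x_0)-(1+2C_2)t$. On this event $\hat\theta_n\ge f(x_0)-(1+2C_2)t$.
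\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:net}]
Let $h_i$ be the maximum of the $i$th coordinate on $S\cap\mathrm{span}(e_1,\dots,e_i)$, and let it be attained at $v_i$. Then
\begin{align}
\label{flag}
\frac{2^d}{d!}\prod_ih_i\le|S|\le2^d\prod_ih_i.
\end{align}
The first inequality holds because $S$ contains the convex hull of the points $\pm v_i$. The second follows by induction from Brunn's theorem \cite{BF}, which implies that the central section of a symmetric convex body is the largest among all sections parallel to it.

(i) Let $\|\cdot\|_S$ be the norm with unit ball $S$. Let $\Gamma_{ii}$ be the power of $2$ in $(2^{-d-1}h_i,2^{-d}h_i]$. We construct the columns $a_1,\dots,a_d$ of $A$ in turn. Given $a_1,\dots,a_{i-1}$, which span the same space as $e_1,\dots,e_{i-1}$, write
\begin{align*}
\frac{\Gamma_{ii}}{h_i}\,v_i=\Gamma_{ii}e_i+\sum_{l<i}c_la_l,\qquad\text{and put}\qquad a_i=\Gamma_{ii}e_i+\sum_{l<i}\lfloor c_l\rfloor a_l.
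\end{align*}
Then $A\in\mathcal A$, and $\|a_i\|_S\le2^{-d}+\sum_{l<i}\|a_l\|_S$. By induction $\|a_i\|_S\le2^{i-1-d}$. So $\sum_i\|a_i\|_S\le1$, which gives $AQ\subset S$. The bound for $\det A$ follows from (\ref{flag}).

(ii) Let $W=|S|/w$. We may assume that at least one such matrix exists, so that $W\ge1$. For any such $A=\Gamma Z$, the $i$th column lies in $S\cap\mathrm{span}(e_1,\dots,e_i)$, so $\Gamma_{ii}\le h_i$. By (\ref{flag}), $\prod_i(h_i/\Gamma_{ii})\le d!\,W$. Each $\Gamma_{ii}$ therefore takes at most $1+\log_2(d!\,W)\le CW$ values.

Now fix $\Gamma$ and one such matrix $A=\Gamma Z$. Since $A\mathbb Z^d=\Gamma\mathbb Z^d$, the sets $v+A(-\frac12,\frac12)^d$, for $v\in S\cap\Gamma\mathbb Z^d$, are disjoint. They have volume $w$ and lie in $\frac32S$. So $S\cap\Gamma\mathbb Z^d$ has at most $(3/2)^dW$ points. Each column of each matrix with this $\Gamma$ is one of these points. The total number of matrices is at most $(CW)^d(CW)^d$.
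\end{proof}

\begin{proof}[Proof of Theorem \ref{th:convex}]
We first verify (P1)--(P4). The cells of $A/q^k$, for $k\ge1$, lie in $x_0+AQ/q$. So (P4) follows from condition (i) of Section \ref{sec:convex}. By condition (ii), all $\mu_l$ and $\nu_l$ are at least $1/(2d+2)$. The absolute values of the coefficients in (\ref{convexUL}) thus add up to at most $1+2/\nu_0\le K+1$, which is (P3).

Let $\bar f_l$ be the mean of $f(X_i)$ over the design points in cell $l$. By Jensen's inequality $f(\bar X_l)\le\bar f_l$, and so
\begin{align*}
f(x_0)\le\sum_{l=0}^d\mu_lf(\bar X_l)\le\sum_{l=0}^d\mu_l\bar f_l=\E^X\hat U_A.
\end{align*}
Each design point $X_i$ in the cell $*$ is a convex combination of $x_0,\bar X_1,\dots,\bar X_d$, with weights $\nu_l(X_i)$ that are affine in $X_i$. Hence $f(X_i)\le\nu_0(X_i)f(x_0)+\sum_{l\ge1}\nu_l(X_i)\bar f_l$. Averaging over the cell gives $\bar f_*\le\nu_0f(x_0)+\sum_{l\ge1}\nu_l\bar f_l$, that is, $\E^X\hat L_A\le f(x_0)$. This proves (P1).

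Both statistics in (\ref{convexUL}) are unbiased for affine functions. So neither $\Delta_A$ nor $\tau$ changes if we subtract from $f$ a supporting affine function at $x_0$. For (P2) we may therefore assume that $f\ge0=f(x_0)$. Then $f\le\tau(A)$ on $x_0+AQ$, and so
\begin{align*}
\Delta_A\le\tau(A)+\tau(A)/\nu_0\le K\tau(A).
\end{align*}
On the other hand, by (P1),
\begin{align*}
\Delta_A\ge\E^X\hat U_A\ge\sum_{l=0}^d\mu_lf(\bar X_l)\ge\frac1{2d+2}\max_{0\le l\le d}f(\bar X_l).
\end{align*}
The convex hull of $\bar X_0,\dots,\bar X_d$ contains $x_0+AQ/q$. Hence $f\le(2d+2)\Delta_A$ on that set, and $\tau(A/q)\le K\Delta_A$. The inequality $\tau(A/q)\le\tau(A)$ is clear. By Lemma \ref{lem:selection}, $I_n$ is honest for $\CC$.

It remains to check (a) and (b) of Lemma \ref{lem:selection}. The set $S_{2\omega}$ is convex and symmetric, and $|S_{2\omega}|>\sigma^2/(4n\omega^2)$ by (\ref{balance}). It contains its closure scaled by $1/2$. Applying Lemma \ref{lem:net}(i) to the latter set, we get a frame with $\tau(A)\le2\omega$ and $s(A)\le C\omega$. So (a) holds with $t=C\omega$, where we take $C\ge2$.

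Let $r\ge t$. By (\ref{dilation}) and (\ref{balance}),
\begin{align*}
|S_r|\le(2r/\omega)^d\,|S_{\omega/2}|\le C(r/\omega)^d\frac{\sigma^2}{n\omega^2}\,.
\end{align*}
A frame of size $w$ with $\tau(A/q)\le r$ and $s(A)\le r$ satisfies $AQ\subset qS_r$ and $w\ge\sigma^2/(nr^2)$. In that case $|qS_r|/w\le C(r/\omega)^{d+2}$. By Lemma \ref{lem:net}(ii), applied to the closure of $qS_r$, there are at most $C(r/t)^{2d(d+2)}$ such frames. So (b) holds with $a=2d(d+2)$ and a constant $M$. We conclude that
\begin{align}
\label{convexfinal}
\ell_f(I_n)\le C\,\omega_n(f;\CC)\qquad\text{for all }f\in\CC.
\end{align}
Since $\omega_n(f;\M\cap\CC)=\omega_n(f;\CC)$ by definition, the lower bound in Lemma \ref{lem:benchmark} completes the proof for both classes.
\end{proof}

\end{document}
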